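\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Sharp upper bounds for moments of Hecke--Maass forms\\ on arithmetic hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

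\begin{document}
\maketitle

\begin{abstract}
Let $\phi$ be an $L^2$-normalized Hecke--Maass form of spectral parameter $T$ on a compact congruence hyperbolic three-manifold. Under the generalized Riemann hypothesis, we prove that the set where $|\phi|>V$ has volume $O(V^{-5})$, uniformly in $\phi$. Every moment of order less than five is therefore bounded, as the random wave model predicts. We also obtain $\|\phi\|_\infty\ll T^{3/5}$. The Ramanujan conjecture is not assumed. The proof combines Harper's method for moments of $L$-functions with a stopping time argument on small balls.
\end{abstract}

\section{Introduction}

A basic question in arithmetic quantum chaos asks how large a high-energy eigenfunction can be, and how often. We study it in dimension three. Let $F$ be a number field with exactly one complex place, and let $G$ be the group of units, modulo the centre, of a quaternion division algebra over $F$ that ramifies at every real place. Let $K_\infty$ be a maximal compact subgroup of $G(F\otimes\mathbb{R})$ and let $K_f\subset G(\A_f)$ be compact and open. Then
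\[
X=G(F)\backslash G(\A)/K_\infty K_f
\]
is a finite union of compact quotients $\Gamma_c\backslash\HH^3$. After passing to a finite cover, we may assume that the groups $\Gamma_c$ are torsion-free. We fix a finite set $S$ of primes, containing those at which the algebra ramifies, such that $K_f=K_S\times\prod_{\p\notin S}\mathrm{PGL}_2(\mathcal{O}_\p)$. All implied constants may depend on these data.

A \emph{Hecke--Maass form} on $X$ is a joint eigenfunction of the Laplacian and the Hecke operators at the primes outside $S$. Throughout, $\phi$ is such a form, with $\|\phi\|_2=1$ and Laplace eigenvalue $1+T^2$, where $T\ge2$. There is no loss in taking $\phi$ real. The moments that concern us are
\[
M_p(\phi)=\int_X|\phi(z)|^p\,dz .
\]
Sogge's estimates \cite{So88}, which hold on any compact three-manifold, give $M_p(\phi)\ll T^{p-3}$ for $p\ge4$. Berry's random wave model \cite{Be} suggests instead that
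\begin{equation}\label{expected}
M_p(\phi)\ll_p1 .
\end{equation}
In dimension three this cannot hold for every $p$. Rudnick and Sarnak \cite{RuSa} found manifolds carrying forms with $\|\phi\|_\infty\gg T^{1/2}$ (see also Mili\'cevi\'c \cite{Mi}), and these forms violate \eqref{expected} when $p>6$. The problem is to prove \eqref{expected} for as much of the range $2<p\le6$ as possible.

On surfaces, much of the work has concerned $p=4$, where the triple product formula turns the moment into a mean value of $L$-functions. Buttcane and Khan \cite{BuKh} evaluated the fourth moment on the modular surface under the Lindel\"of hypothesis. Ki \cite{Ki} bounded it by $T^\varepsilon$ unconditionally, and a recent preprint of Zhu \cite{Zh} gives the asymptotic formula unconditionally. For holomorphic forms of large weight, Zenz \cite{Ze} proved that the fourth moment is bounded under the generalized Riemann hypothesis (GRH).

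Less is known in dimension three. Hou \cite{Ho} has improved Sogge's exponents for $2<p<4$ by amplification. For congruence subgroups of $\mathrm{SL}_2(\mathbb{Z}[i])$, Blomer, Harcos and Mili\'cevi\'c \cite{BHM} proved $\|\phi\|_\infty\ll T^{5/6+\varepsilon}$. The triple product formula, studied in this setting by Marshall \cite{Ma}, gives $M_4(\phi)\ll T^\varepsilon$ under the Lindel\"of hypothesis by way of Parseval's identity. We know of no earlier proof of \eqref{expected} on $X$ for any $p>2$, even on GRH. Our main result establishes it for all $p<5$.

\begin{theorem}\label{Thm1}
Assume GRH. Then
\[
\vol\{z\in X:|\phi(z)|>V\}\ll V^{-5}
\]
uniformly in $\phi$ and $V>0$. Moreover $\|\phi\|_\infty\ll T^{3/5}$.
\end{theorem}

The $L$-functions for which GRH is needed are listed in \eqref{list}. Note that the theorem controls moments beyond the fourth, for which no expression in terms of $L$-functions is known. If one accepts a loss of $T^\varepsilon$, a weaker hypothesis suffices, as we show in the last section.

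\begin{theorem}\label{Thm2}
Assume the Lindel\"of hypothesis for the triple product $L$-functions of $X$. Then $M_5(\phi)\ll_\varepsilon T^\varepsilon$ and $\|\phi\|_\infty\ll_\varepsilon T^{3/5+\varepsilon}$.
\end{theorem}

Theorem~\ref{Thm1} has the following consequences.

\begin{corollary}
Assume GRH. Then
\[
M_p(\phi)\asymp_p1\quad(0<p<5),\qquad M_5(\phi)\ll\log T,\qquad M_p(\phi)\ll_pT^{3(p-5)/5}\quad(p>5).
\]
There is also a constant $c>0$ such that each of the sets $\{\phi>c\}$ and $\{\phi<-c\}$ has volume $\gg1$.
\end{corollary}

\begin{proof}
The upper bounds follow from
\[
M_p(\phi)=p\int_0^{\|\phi\|_\infty}V^{p-1}\vol\{|\phi|>V\}\,dV .
\]
Since $M_2(\phi)=1$ and $M_4(\phi)\ll1$, H\"older's inequality gives $M_p(\phi)\gg_p1$ for every $p>0$. The function $\phi$ has mean zero, so its positive and negative parts each have integral $\frac12M_1(\phi)$. Choose $c$ so that this is at least $2c\vol(X)$. By Cauchy--Schwarz,
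\[
c\vol(X)\le\int_{\{\pm\phi>c\}}|\phi|\le\vol\{\pm\phi>c\}^{1/2}.\qedhere
\]
\end{proof}

We do not obtain asymptotic formulas for the moments, and \eqref{expected} remains open for $5\le p\le6$.

\section{An outline of the proof of Theorem~\ref{Thm1}}

Let $\cE_r(z)$ be the average of $\phi^2$ over the ball $B(z,r)$. Hezari and Rivi\`ere \cite{HeRi} and Sogge \cite{So16} observed that a bound for $\cE_r$ at every point improves the general $L^p$ estimates. We use this observation with a radius that depends on the point.

Shrink the ball about $z$ until $\cE_r(z)$ first exceeds a large constant, as in the Calder\'on--Zygmund decomposition. Suppose that this happens at $r=\rho/T$. The average over the ball of twice the radius is still bounded, so Sogge's local estimates show that $|\phi|\ll\rho$ on $B(z,r)$, and that the average of $\phi^4$ there is $O(\rho)$. On the other hand, such balls are rare if $\cE_r$ has small variance. For a random wave that variance has order $\rho^{-2}$. If the same bound holds for $\phi$, the balls at this scale contribute $O(\rho^{-1})$ to the fourth moment. Only the scales $\rho\gg V$ can produce values larger than $V$, and hence
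\begin{equation}\label{tail}
\int_{\{|\phi|>V\}}\phi^4\ll V^{-1}
\end{equation}
for large $V$. This implies the first assertion of Theorem~\ref{Thm1}.

On the modular surface, Humphries \cite{Hu} bounded such variances under the Lindel\"of hypothesis. That hypothesis loses a factor $T^\varepsilon$, which is fatal when $\rho$ is small. We need a bound of the exact order for a spectral average of triple product $L$-values. We obtain it by Harper's refinement \cite{Ha} of the method of Soundararajan \cite{Sou}, which is also the tool used by Zenz \cite{Ze}. We use the even truncations of the exponential series from Radziwi\l\l\ and Soundararajan \cite{RaSo}, and we phrase the argument as a comparison with an independent random model, as Kirila \cite{Kir} does for sums over zeros of the zeta-function.

Without the Ramanujan conjecture, cubes and higher powers of small primes cannot be discarded. We keep the powers up to the fifth and control them by an exact local integral (Lemma~\ref{Lem-local}).

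\section{An upper bound for $\log W(\sigma)$}

Let $\{u_\nu\}$ be an orthonormal basis of real Hecke--Maass forms for the orthogonal complement of the locally constant functions in $L^2(X)$. Write $1+t_\nu^2$ for the Laplace eigenvalue of $u_\nu$. By the Jacquet--Langlands correspondence and strong multiplicity one, $\phi$ and $u_\nu$ generate irreducible representations of $G(\A)$. These transfer to cuspidal representations $\pi$ and $\sigma_\nu$ of $\mathrm{PGL}_2(\A)$ whose finite conductors are bounded.

Fix $\sigma=\sigma_\nu$ and $t=t_\nu$. The letter $\p$ will always denote a prime outside $S$, and $q$ its norm. Let $\alpha^{\pm1}$ and $\beta^{\pm1}$ be the Satake parameters of $\pi$ and $\sigma$ at $\p$, and put
\[
a_k=\alpha^k+\alpha^{-k},\qquad b_k=\beta^k+\beta^{-k}.
\]
These numbers are real, and $b_k$ is a fixed polynomial of degree $k$ in the Hecke eigenvalue $\lambda_\sigma(\p)=b_1$. Blomer and Brumley \cite{BlBr} proved the bound $\theta=7/64$ towards the Ramanujan conjecture at every place. In particular,
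\begin{equation}\label{theta}
|\alpha|^{\pm1},\ |\beta|^{\pm1}\le q^\theta,\qquad|\im t|\le2\theta .
\end{equation}

Let $\Ad$ denote the Gelbart--Jacquet lift \cite{GeJa}. By GRH we mean that, for all such $\pi$ and $\sigma$, the completions of
\begin{equation}\label{list}
L(s,\sigma),\qquad L(s,\Ad\sigma),\qquad L(s,\Ad\pi\times\sigma),\qquad L(s,\Ad\pi\times\Ad\pi)
\end{equation}
vanish only on the line $\re s=\frac12$. The first three are entire. For the third, note that if $\Ad\pi$ has a cuspidal constituent of degree two, then that constituent has a nontrivial quadratic central character, whereas $\sigma$ has trivial central character.

We write $L^S$ for the Euler product over the primes outside $S$, and define
\[
W(\sigma)=\frac{|L^S(\frac12,\pi\times\pi\times\sigma)|}{L^S(1,\Ad\pi)^2\,L^S(1,\Ad\sigma)},
\]
where $L(s,\pi\times\pi\times\sigma)=L(s,\sigma)L(s,\Ad\pi\times\sigma)$. For $q\le x$ put $w_k=\max(0,1-k\log q/\log x)$. Define a real polynomial $D_\p(y;x)$, of degree at most five in $y$, by
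\begin{equation}\label{defD}
D_\p(b_1;x)=\sum_{k=1}^5\frac{w_k\,a_k^2b_k}{k\,q^{k/2+k/\log x}}-\frac{w_1}{q}\big(2(a_1^2-1)+(b_1^2-1)\big).
\end{equation}
Its coefficients depend on $\pi$ but not on $\sigma$. By \eqref{theta},
\begin{equation}\label{pointwise}
D_\p(\lambda_\sigma(\p);x)\ll q^{3\theta-1/2}=q^{-11/64}.
\end{equation}

\begin{proposition}\label{Prop-log}
Assume GRH. For $x\ge10$ we have
\[
\log W(\sigma)\le\sum_{q\le x}D_\p(\lambda_\sigma(\p);x)+O\Big(1+\frac{\log(T+|t|)}{\log x}\Big).
\]
In particular,
\begin{equation}\label{lindelof}
W(\sigma)\ll_\varepsilon(T+|t|)^\varepsilon .
\end{equation}
\end{proposition}

\begin{proof}
Let $L(s)$ be one of $L(s,\pi\times\pi\times\sigma)$, $L(s,\Ad\pi)$ and $L(s,\Ad\sigma)$. Write $-L'/L(s)=\sum_n\Lambda_L(n)n^{-s}$, and let $C$ be the analytic conductor, so that $\log C\ll\log(T+|t|)$.

For the triple product we use Chandee's form \cite[Theorem 2.1]{Ch} of Soundararajan's inequality:
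\begin{equation}\label{chandee}
\log|L(\tfrac12)|\le\re\sum_{n\le x}\frac{\Lambda_L(n)}{n^{1/2+1/\log x}\log n}\,\frac{\log(x/n)}{\log x}+O\Big(1+\frac{\log C}{\log x}\Big).
\end{equation}
It is stated there for gamma factors $\Gamma(\frac{s+\mu}2)$ with $\re\mu\ge0$, while we have $\re\mu\ge-\theta$. The hypothesis on $\mu$ serves only to estimate $\Gamma'/\Gamma$ and the contribution of the trivial zeros in $\re s\ge\frac12$. Since $\theta<\frac12$, these estimates hold with different constants.

For the adjoint $L$-functions we start from the identity on which \eqref{chandee} is based \cite[\S2]{Ch}:
\[
-\frac{L'}L(s)=\sum_{n\le x}\frac{\Lambda_L(n)}{n^s}\frac{\log(x/n)}{\log x}+\frac1{\log x}\Big(\frac{L'}L\Big)'(s)+\frac1{\log x}\sum_\varrho\frac{x^{\varrho-s}}{(\varrho-s)^2}.
\]
Here $\varrho$ runs over all zeros, including the trivial ones. On GRH, the Hadamard factorization gives $\sum_\varrho|1-\varrho|^{-2}\ll\log C$ and $L'/L(1)\ll\log C$. Integrating over $1\le s<\infty$, we find that
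\begin{equation}\label{atone}
\log L(1)=\sum_{n\le x}\frac{\Lambda_L(n)}{n\log n}\,\frac{\log(x/n)}{\log x}+O\Big(\frac{\log C}{\log x}\Big).
\end{equation}

Since $3\theta<\frac12$, removing the primes in $S$ changes each side of \eqref{chandee} and \eqref{atone} by $O(1)$. The contribution of $\p^k$ to $\Lambda_L(q^k)$ is $a_k^2b_k\log q$ for the triple product. It is $(a_k^2-1)\log q$ or $(b_k^2-1)\log q$ for the adjoint $L$-functions. By \eqref{theta}, the terms with $k\ge6$ in \eqref{chandee} total $O(\sum_\p q^{-66/64})$, and those with $k\ge2$ in \eqref{atone} total $O(\sum_\p q^{-25/16})$. Both sums converge, and the remaining terms are those in \eqref{defD}.

For \eqref{lindelof}, take $x=10+\log(T+|t|)$ and apply \eqref{pointwise}.
\end{proof}

\section{Reduction to a mean value}\label{Sec-reduction}

The arithmetic input to Theorem~\ref{Thm1} is the following estimate. By Weyl's law, it says that $W(\sigma_\nu)$ is bounded on average.

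\begin{proposition}\label{Prop-mean}
Assume GRH. For $T^{1/10}\le R\le T^2$ we have
\[
\sum_{|t_\nu|\le R}W(\sigma_\nu)\ll R^3 .
\]
\end{proposition}

In this section we deduce Theorem~\ref{Thm1} from Proposition~\ref{Prop-mean}. Both statements are trivial for bounded $T$, so from now on $T$ is large.

\subsection{Triple products}

The spherical function on $\HH^3$ with eigenvalue $1+t^2$ is $\omega_t(u)=\sin(tu)/(t\sinh u)$, where $u$ is the distance from the origin.

\begin{lemma}\label{Lem-triple}
Unconditionally,
\[
|\langle\phi^2,u_\nu\rangle|^2\ll\frac{W(\sigma_\nu)}{T^2(1+|t_\nu|)} .
\]
\end{lemma}

\begin{proof}
Ichino's formula \cite[Theorem 1.1]{Ic} gives
\[
|\langle\phi^2,u_\nu\rangle|^2=c\,W(\sigma_\nu)\,\Big|\int\langle g\phi,\phi\rangle^2\langle gu_\nu,u_\nu\rangle\,dg\Big| .
\]
The integral is over the product of the groups $G(F_v)$ with $v$ archimedean or in $S$, and $c$ depends only on our fixed data. The $K_\infty$-fixed vector at infinity is unique up to scalars, so the integral factors into an archimedean part and an $S$-part.

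For $v\in S$, either $G(F_v)$ is compact or $G(F_v)=\mathrm{PGL}_2(F_v)$. In the latter case let $\Xi_v$ be the Harish-Chandra function. The matrix coefficients of $K_S$-fixed unit vectors are $O(\prod_v\Xi_v^{1-2\theta})$; see \cite[\S2.5]{MiVe}. Since $3(1-2\theta)>2$ and $\Xi_v\in L^{2+\varepsilon}$, the $S$-part is $O(1)$.

The real places contribute a constant. At the complex place we obtain a constant multiple of
\[
\int_0^\infty\omega_T(u)^2\omega_t(u)\sinh^2u\,du
=\frac{\pi}{8T^2t}\Big(2\tanh\frac{\pi t}2-\tanh\frac{\pi(2T+t)}2+\tanh\frac{\pi(2T-t)}2\Big),
\]
where $t=t_\nu$. This evaluation follows from $\int_0^\infty\sin(au)/\sinh u\,du=\frac\pi2\tanh\frac{\pi a}2$. The expression in parentheses is odd in $t$, and it is holomorphic and bounded in $|\im t|\le\frac12$, uniformly in $T$. The integral is therefore $O(T^{-2}(1+|t|)^{-1})$ for $|\im t|\le2\theta$.
\end{proof}

\subsection{The variance in small balls}

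Let $v(r)$ be the volume of a ball of radius $r$ in $\HH^3$. Fix $r_0\le1$ so small that balls of radius $2r_0$ embed in $X$ and $v(2r)\le9v(r)$ for $r\le r_0$. Let $A_r$ be the operator that averages over balls of radius $r$ in $\HH^3$. It acts on an eigenfunction with parameter $t$ by the real scalar
\[
h_r(t)=\frac{4\pi}{v(r)}\int_0^r\omega_t(u)\sinh^2u\,du .
\]
We have $|h_r(t)|\le1$. For real $t$ and $r\le1$, one integration by parts gives $h_r(t)\ll(rt)^{-2}$.

Put $\cE_r=A_r(\phi^2)$. Let $f_0$ be the projection of $\phi^2$ onto the locally constant functions, and set
\[
\Var(r)=\int_X(\cE_r-f_0)^2 .
\]

\begin{lemma}\label{Lem-variance}
Assume GRH. For $1/T\le r\le r_0$ we have $\Var(r)\ll(Tr)^{-2}+T^{-7/4}$.
\end{lemma}

\begin{proof}
By Parseval's identity and Lemma~\ref{Lem-triple},
\begin{equation}\label{parseval}
\Var(r)=\sum_\nu h_r(t_\nu)^2|\langle\phi^2,u_\nu\rangle|^2\ll\frac1{T^2}\sum_{R=1,2,4,\dots}\frac{\min(1,(rR)^{-4})}R\sum_{|t_\nu|\le R}W(\sigma_\nu).
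\end{equation}
By Proposition~\ref{Prop-mean}, the range $T^{1/10}\le R\le T^2$ contributes $O(r^{-2})$ to the sum over $R$. For other $R$, the inner sum is $O(R^3(TR)^\varepsilon)$ by \eqref{lindelof} and Weyl's law. The smaller $R$ therefore contribute $O(T^{1/5+2\varepsilon})$, and the larger $R$ contribute $O(r^{-4}T^{-4+3\varepsilon})$. Both are $O(T^{1/4})$.
\end{proof}

\subsection{Deduction of Theorem~\ref{Thm1}}\label{Sec-stopping}

We use Sogge's localized estimates \cite[(2.6) and \S3]{So16}. In dimension three they state that
\begin{equation}\label{sogge}
\|\phi\|_{L^p(B(z,r))}\ll r^{-1/2}\,T^{1-3/p}\,\|\phi\|_{L^2(B(z,2r))}\qquad(4\le p\le\infty)
\end{equation}
for $z\in X$ and $1/T\le r\le r_0$. Taking $p=\infty$ and $p=4$, we see that
\begin{equation}\label{localbounds}
\cE_{2r}(z)\ll1\quad\Longrightarrow\quad\sup_{B(z,r)}|\phi|\ll Tr\quad\text{and}\quad\int_{B(z,r)}\phi^4\ll Tr\cdot r^3 .
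\end{equation}

Put $r_k=2^{-k}r_0$ and $\rho_k=Tr_k$ for $0\le k\le k_1$, where $k_1$ is defined by $1\le\rho_{k_1}<2$. Let $c_0=1/v(r_0)$. Since $\|\phi\|_2=1$, we have $\cE_{r_0}\le c_0$ and $f_0\le c_0$ everywhere. For $1\le k\le k_1$ define
\[
\Omega_k=\{z\in X:\ \cE_{r_k}(z)>18c_0,\ \text{and}\ \cE_{r_i}(z)\le18c_0\ \text{for all}\ i<k\}.
\]
If $z$ lies in none of these sets, then \eqref{localbounds} with $r=r_{k_1}$ gives $|\phi(z)|\le V_0$ for some constant $V_0$.

Suppose that $\Omega_k$ is nonempty, and write $r=r_k$. Let $z_1,\dots,z_N$ be a maximal $r$-separated subset of $\Omega_k$. The balls $B(z_i,r)$ cover $\Omega_k$, and the balls $B(z_i,r/2)$ are disjoint. If $z\in B(z_i,r/2)$, then $B(z,2r)$ contains $B(z_i,r)$, and so
\[
\cE_{2r}(z)-f_0(z)\ge\tfrac19\cE_r(z_i)-c_0>c_0 .
\]
Hence, by Lemma~\ref{Lem-variance},
\begin{equation}\label{count}
Nr^3\ll\Var(2r)\ll(Tr)^{-2}+T^{-7/4}.
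\end{equation}
As $N\ge1$, this forces $r\ll T^{-2/5}$, that is, $\rho_k\ll T^{3/5}$. In that range the last term of \eqref{count} may be dropped, and $Nr^3\ll\rho_k^{-2}$.

Since $\cE_{2r}(z_i)\le18c_0$, we may apply \eqref{localbounds} to each $B(z_i,r)$. This gives
\begin{equation}\label{onOmega}
\sup_{\Omega_k}|\phi|\ll\rho_k,\qquad\int_{\Omega_k}\phi^4\ll\rho_kNr^3\ll\rho_k^{-1}.
\end{equation}
The first estimate shows that $\|\phi\|_\infty\ll T^{3/5}$. It also shows that for $V\ge V_0$ the set $\{|\phi|>V\}$ is covered by the $\Omega_k$ with $\rho_k\gg V$. Summing the second estimate over these $k$ proves \eqref{tail}, and hence $\vol\{|\phi|>V\}\ll V^{-5}$. For $V<V_0$ this bound is trivial. \qed

\section{Notation and setup}\label{Sec-setup}

It remains to prove Proposition~\ref{Prop-mean}. Let $n_*$ be a sufficiently large constant, and let $T$ be large in terms of $n_*$. Define
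\[
x_i=(\log T)^{2^i},\qquad n_i=\frac{\log T}{\log x_i},\qquad J=\max\{i:n_i\ge n_*\}.
\]
Thus $n_{i+1}=n_i/2$ and $n_*\le n_J<2n_*$. We also put
\[
Z_i=n_i^{19/20},\qquad\ell_i=2\lceil5Z_i\rceil,\qquad m_i=\lfloor n_i/1000\rfloor .
\]
Let $I_0$ be the set of $\p$ with $q\le x_0$. For $i\ge1$, let $I_i$ be the set of $\p$ with $x_{i-1}<q\le x_i$. For a real sequence $y=(y_\p)$ and $0\le i\le j\le J$, set
\[
D_{i,j}(y)=\sum_{\p\in I_i}D_\p(y_\p;x_j).
\]
Write $\lambda_\nu=(\lambda_{\sigma_\nu}(\p))_\p$. When $|t_\nu|\le T^2$, Proposition~\ref{Prop-log} reads
\begin{equation}\label{logW}
\log W(\sigma_\nu)\le\sum_{i=0}^jD_{i,j}(\lambda_\nu)+O(n_j)\qquad(0\le j\le J).
\end{equation}

Call the block $I_i$ \emph{regular} for $\nu$ if $|D_{i,l}(\lambda_\nu)|\le Z_i$ for all $i\le l\le J$. By \eqref{pointwise} we have $D_{0,l}(\lambda_\nu)\ll(\log T)^{53/64}$, so $I_0$ is regular for every $\nu$. Let $\cF_J$ be the set of $\nu$ with $|t_\nu|\le R$ for which all the blocks $I_0,\dots,I_J$ are regular. For $0\le j<J$, let $\cF_j$ be the set of $\nu$ with $|t_\nu|\le R$ for which $I_0,\dots,I_j$ are regular and $I_{j+1}$ is not. The sets $\cF_0,\dots,\cF_J$ partition the range of summation in Proposition~\ref{Prop-mean}.

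Our model for $\lambda_\nu$ is a sequence $Y=(Y_\p)$ of independent random variables in $[-2,2]$. The law of $Y_\p$ is the Plancherel measure
\begin{equation}\label{plancherel}
d\mu_q(y)=\frac{1+q^{-1}}{|1-\beta^2/q|^2}\,d\mu_\infty(y),\qquad d\mu_\infty(y)=\frac{\sqrt{4-y^2}}{2\pi}\,dy,
\end{equation}
where $y=\beta+\beta^{-1}$. Define the polynomials $U_m$ by $U_m(\beta+\beta^{-1})=\beta^m+\beta^{m-2}+\dots+\beta^{-m}$. For an ideal $\n$ prime to $S$, put $U_\n(y)=\prod_{\p^m\|\n}U_m(y_\p)$. These polynomials are orthonormal for the product of the measures $\mu_\infty$, and
\begin{equation}\label{modelmean}
\E\,U_\n(Y)=\begin{cases}\Nm\n^{-1/2}&\text{if $\n$ is a square},\\0&\text{otherwise}.\end{cases}
\end{equation}

We say that a polynomial $P(y)$ has \emph{length} at most $N$ if each of its monomials $\prod y_\p^{e_\p}$ satisfies $\prod q^{e_\p}\le N$. We write $\|P\|$ for the maximum of $|P(y)|$ when every $y_\p$ lies in $[-2,2]$.

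Finally, put $\kappa_\p=(1+a_1^2)/\sqrt q$. Then $q^{-1/2}\le\kappa_\p\ll q^{2\theta-1/2}$, and $a_k^2q^{-k/2}\ll\kappa_\p^k$ for $k\le5$. Since $\E Y_\p=0$, it follows that
\begin{equation}\label{sizes}
D_\p(Y_\p;x)\ll\kappa_\p,\qquad\E\,D_\p(Y_\p;x)\ll\kappa_\p^2 .
\end{equation}

\section{Some lemmas}

The first lemma compares the spectrum of $X$ with the model. It is unconditional.

\begin{lemma}\label{Lem-trace}
Let $R\ge1$. Let $P$ be a polynomial of length at most $N$ which is nonnegative at all real arguments. Then
\[
\sum_{|t_\nu|\le R}P(\lambda_\nu)\ll R^3\,\E P(Y)+RN^2\|P\| .
\]
\end{lemma}

\begin{proof}
Let $r=1/(2R)$. The operator $A_r^2$ is given on $\HH^3$ by a continuous kernel $k(d(z,w))$, where $0\le k\ll R^3$ and $k$ is supported in $[0,1/R]$. Its eigenvalues $h_r(t)^2$ are nonnegative, and they are $\gg1$ for $|t|\le R$.

Let $\cM(\n)\subset G(\A_f)$ be the following set. Its component at $S$ is $K_S$. At each $\p$, its component is the image of the integral matrices whose determinant has the same valuation as $\n$. It is a union of $\sum_{\mathfrak{d}\mid\n}\Nm\mathfrak{d}\ll\Nm\n^{3/2}$ cosets of $K_f$. The Hecke operator
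\[
H(\n)u(g)=\Nm\n^{-1/2}\sum_{h\in\cM(\n)/K_f}u(gh)
\]
has eigenvalue $U_\n(\lambda_\nu)$ on $u_\nu$.

Choose $g_c\in G(\A_f)$ representing the components of $X$, so that $\Gamma_c=G(F)\cap g_cK_fg_c^{-1}$. Let $X_c\subset\HH^3$ be a bounded fundamental domain for $\Gamma_c$. Since $A_r$ is Hilbert--Schmidt,
\begin{equation}\label{trace}
\operatorname{tr}\big(A_r^2H(\n)\big)=\Nm\n^{-1/2}\sum_c\ \sum_{\gamma\in G(F)\cap g_c\cM(\n)g_c^{-1}}\ \int_{X_c}k(d(z,\gamma z))\,dz .
\end{equation}
The identity element occurs exactly when $\n$ is a square. By \eqref{modelmean}, it contributes $\vol(X)k(0)\,\E U_\n(Y)$.

The elements $\gamma$ lie in $O(\Nm\n^{3/2})$ cosets of $\Gamma_c$. Since $X_c$ is bounded, each coset contains $O(1)$ elements for which the integral is nonzero. For $\gamma\ne1$, use the reduced trace and norm to form
\[
\tau=\frac{\operatorname{trd}(\gamma)^2}{\operatorname{nrd}(\gamma)}-4\in F .
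\]
We have $\tau\ne0$, because the quaternion algebra is a division algebra. At a prime in $S$ the element $\gamma$ lies in a compact group, so $\tau$ is integral there. Together with the definition of $\cM(\n)$, this shows that $\tau\n$ is an integral ideal. At the real places $|\tau|\le4$. The product formula therefore gives $|\tau|\gg\Nm\n^{-1/2}$ at the complex place.

In $\mathrm{PGL}_2(\C)$ the element $\gamma$ has an axis and a complex translation length $a+i\vartheta$. These satisfy $|\tau|/4=\sinh^2(a/2)+\sin^2(\vartheta/2)$. If $z$ is at distance $\delta$ from the axis, then
\[
\sinh^2\frac{d(z,\gamma z)}2=\sinh^2\frac a2\,\cosh^2\delta+\sin^2\frac\vartheta2\,\sinh^2\delta\ge\frac{|\tau|}4\sinh^2\delta .
\]
So the integrand in \eqref{trace} vanishes unless $\delta\ll\Nm\n^{1/4}/R$. This confines $z$ to a subset of $X_c$ of volume $O(\Nm\n^{1/2}R^{-2})$. We conclude that
\begin{equation}\label{traceestimate}
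\operatorname{tr}\big(A_r^2H(\n)\big)=\vol(X)k(0)\,\E U_\n(Y)+O(R\,\Nm\n^{3/2}).
\end{equation}

Now write $P=\sum_{\Nm\n\le N}c(\n)U_\n$. Orthonormality gives $\sum|c(\n)|^2\le\|P\|^2$, and hence $\sum|c(\n)|\ll N^{1/2}\|P\|$. Multiply \eqref{traceestimate} by $c(\n)$ and sum over $\n$. On the left we obtain $\sum_\nu h_r(t_\nu)^2P(\lambda_\nu)$, together with similar terms from the locally constant eigenfunctions. All Hecke eigenvalues are real, so every term is nonnegative. Keeping only the $\nu$ with $|t_\nu|\le R$ proves the lemma.
\end{proof}

The next lemma is our substitute for the Ramanujan conjecture for $\pi$.

\begin{lemma}\label{Lem-primes}
Assume GRH. For $x\ge2$,
\begin{equation}\label{primesum}
\sum_{q\le x}\kappa_\p^2\log q\ll\log x+(\log T)^{7/8}.
\end{equation}
Moreover $\sum_{\p\in I_i}\kappa_\p^2\ll n_i^{7/8}$ for $0\le i\le J$.
\end{lemma}

\begin{proof}
The coefficient of $-L'/L(s,\Ad\pi\times\Ad\pi)$ at $\p^k$ is $(a_k^2-1)^2\log q\ge0$. Apply the explicit formula \cite[Theorem 5.11]{IwKo} with a smooth, nonnegative, compactly supported majorant of $[y,2y]$. There are $O(1)$ poles, which contribute $O(y)$. The primes in $S$ contribute $O(y^{4\theta})$. On GRH, the zeros and the archimedean terms contribute $O(y^{1/2}\log T)$. Thus
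\[
\sum_{y<q\le2y}(a_1^2-1)^2\log q\ll y+y^{1/2}\log T .
\]
Since $q\kappa_\p^2\ll1+(a_1^2-1)^2$, each dyadic range above $(\log T)^2$ contributes $O(1)$ to \eqref{primesum}. For the remaining primes we use $\kappa_\p^2\ll q^{4\theta-1}$. They contribute $O((\log T)^{8\theta})$, and $8\theta=7/8$.

For $i\ge1$, the bound \eqref{primesum} gives
\[
\sum_{\p\in I_i}\kappa_\p^2\ll1+\frac{(\log T)^{7/8}}{\log x_i}\ll n_i^{7/8}.
\]
For $i=0$, the pointwise bound gives $O((\log T)^{4\theta})$, which is $O(n_0^{7/8})$.
\end{proof}

We now compute the mean of the model. The adjoint $L$-values in the denominator of $W(\sigma)$ are essential here.

\begin{lemma}\label{Lem-local}
For $x\ge10$ and $q\le x$,
\[
\E\exp D_\p(Y_\p;x)=1+O\Big(q^{-3/2}+\kappa_\p^2\frac{\log q}{\log x}\Big).
\]
Consequently, on GRH, $\prod_{i=0}^j\E\exp D_{i,j}(Y)\le e^{O(n_j)}$ for $0\le j\le J$.
\end{lemma}

\begin{proof}
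Let $W_\p(y)$ be the Euler factor of $W(\sigma)$ at $\p$, regarded as a function of $y=\beta+\beta^{-1}\in[-2,2]$. We claim that
\begin{equation}\label{exact}
\E\,W_\p(Y_\p)=(1-q^{-2})^2 .
\end{equation}
By \eqref{plancherel} we have $d\mu_q=(1-q^{-2})L_\p(1,\Ad\sigma)\,d\mu_\infty$. Hence
\[
\E\,W_\p(Y_\p)=\frac{1-q^{-2}}{L_\p(1,\Ad\pi)^2}\int\prod_{i=1}^4\frac1{1-yz_i+z_i^2}\,d\mu_\infty(y),
\]
where $(z_1,\dots,z_4)=q^{-1/2}(\alpha^2,1,1,\alpha^{-2})$. For $|z_i|<1$ the integral equals
\[
(1-z_1z_2z_3z_4)\prod_{i<j}(1-z_iz_j)^{-1};
\]
this is the Askey--Wilson integral \cite{AsWi} with base $0$. For our $z_i$ it equals $(1-q^{-2})L_\p(1,\Ad\pi)^2$, which proves \eqref{exact}.

Write $D=D_\p(Y_\p;x)$. Let $D^*$ be obtained from $D$ by replacing each $w_k$ and each $q^{-k/\log x}$ by $1$. The terms of $\log W_\p(Y_\p)$ that are missing from $D^*$ total
\[
O\big(q^{6(2\theta-1/2)}+q^{2(2\theta-1)}\big)=O(q^{-3/2}).
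\]
So \eqref{exact} gives $\E e^{D^*}=1+O(q^{-3/2})$.

Put $\eta=\log q/\log x$. Each weight that we replaced is $1+O(\eta)$. Therefore $D-D^*=cY_\p+O(\eta\kappa_\p^2)$, with a constant $c\ll\eta\kappa_\p$. Both $D$ and $D^*$ are $O(\kappa_\p)$, so
\[
e^D-e^{D^*}=(D-D^*)(1+O(\kappa_\p))=cY_\p+O(\eta\kappa_\p^2).
\]
Taking expectations proves the first assertion. The second follows from independence and \eqref{primesum}.
\end{proof}

To use Lemma~\ref{Lem-trace} we replace exponentials by the polynomials $E_\ell(u)=\sum_{k=0}^\ell u^k/k!$.

\begin{lemma}\label{Lem-Taylor}
Let $\ell\ge2$ be even and let $u$ be real. Then
\[
0<E_\ell(u)\le e^u+e^{3|u|-\ell}.
\]
If $|u|\le\ell/10$, then $e^u\le(1+e^{-\ell})E_\ell(u)$.
\end{lemma}

\begin{proof}
The first assertion is clear for $u\ge0$. For $u<0$, Taylor's theorem gives
\[
0\le E_\ell(u)-e^u\le\frac{|u|^{\ell+1}}{(\ell+1)!}\le3^{-\ell-1}e^{3|u|}.
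\]
If $|u|\le\ell/10$, then Taylor's theorem and the inequality $k!\ge(k/e)^k$ give
\[
|1-e^{-u}E_\ell(u)|\le e^{\ell/5}(e/10)^{\ell+1}\le\tfrac12e^{-\ell}.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lem-blocks}
Assume GRH. If $n_*$ is large enough, then for $0\le i\le j\le J$ we have
\begin{align}
\E\,E_{\ell_i}(D_{i,j}(Y))&\le(1+e^{-\ell_i/2})\,\E\exp D_{i,j}(Y),\label{block1}\\
\E\,\big(D_{i,j}(Y)/Z_i\big)^{2m_i}&\le\exp(-10^{-5}n_i\log n_i).\label{block2}
\end{align}
\end{lemma}

\begin{proof}
Write $D=D_{i,j}(Y)$ and drop the subscript $i$ from $n_i$, $\ell_i$, $m_i$ and $Z_i$. Hoeffding's lemma, \eqref{sizes} and Lemma~\ref{Lem-primes} give
\begin{equation}\label{mgf}
\E e^{sD}\le\exp\big(C(|s|+s^2)n^{7/8}\big)
\end{equation}
for all real $s$, with a constant $C$ that does not depend on $n_*$.

By Cauchy--Schwarz, $\E e^D\ge1/\E e^{-D}\ge\exp(-2Cn^{7/8})$. Lemma~\ref{Lem-Taylor} and \eqref{mgf} now give
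\[
\E E_\ell(D)\le\E e^D+2\exp(12Cn^{7/8}-\ell)\le\big(1+2\exp(14Cn^{7/8}-\ell)\big)\E e^D .
\]
Since $\ell\ge10n^{19/20}$, this proves \eqref{block1}.

For \eqref{block2}, use $D^{2m}\le(2m/s)^{2m}e^{s|D|}$ with $s=n^{1/16}$. By \eqref{mgf},
\[
\E D^{2m}\le2e^{2Cn}(2m/s)^{2m}\le(C'n^{15/16})^{2m},
\]
because $m\asymp n$. Hence $\E(D/Z)^{2m}\le(C'n^{-1/80})^{2m}\le n^{-m/50}$. Finally, $m\ge n/2000$.
\end{proof}

\section{Proof of Proposition~\ref{Prop-mean}}

We bound the sum over each set $\cF_j$ by the sum of a nonnegative polynomial over all $\nu$ with $|t_\nu|\le R$.

\subsection{The majorants}

Put $Q_J=1$, and for $0\le j<J$ put
\[
Q_j(y)=\sum_{l=j+1}^J\Big(\frac{D_{j+1,l}(y)}{Z_{j+1}}\Big)^{2m_{j+1}}.
\]
For $0\le j\le J$, define
\[
P_j(y)=Q_j(y)\prod_{i=0}^jE_{\ell_i}(D_{i,j}(y)).
\]
By Lemma~\ref{Lem-Taylor}, $P_j$ is nonnegative at all real arguments.

If $\nu\in\cF_j$, then $Q_j(\lambda_\nu)\ge1$, and $|D_{i,j}(\lambda_\nu)|\le Z_i\le\ell_i/10$ for $i\le j$. The numbers $n_i$ form a geometric progression, so $\sum_ie^{-\ell_i/2}\ll1$. Thus \eqref{logW} and Lemma~\ref{Lem-Taylor} give
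\begin{equation}\label{majorant}
W(\sigma_\nu)\le e^{O(n_j)}P_j(\lambda_\nu)\qquad(\nu\in\cF_j).
\end{equation}

The polynomial $D_{i,l}$ has length at most $x_i^5$, and $1+\|D_{i,l}\|\le x_i^2$ for large $T$. Also $|E_\ell(u)|\le(1+|u|)^\ell$. So the length and the norm of the product over $i$ in $P_j$ are both at most
\[
\prod_{i=0}^Jx_i^{5\ell_i}=T^{5\sum_i\ell_i/n_i}\le T^{1/100},
\]
since $\sum_i\ell_i/n_i\ll n_*^{-1/20}$. For $j<J$, the length of $Q_j$ is at most $x_{j+1}^{10m_{j+1}}\le T^{1/100}$. Its norm is at most $Jx_{j+1}^{4m_{j+1}}\le T^{1/100}$.

Hence $P_j$ has length and norm at most $T^{1/50}$. Combining \eqref{majorant} with Lemma~\ref{Lem-trace}, we obtain
\begin{equation}\label{afterTrace}
\sum_{\nu\in\cF_j}W(\sigma_\nu)\le e^{O(n_j)}\big(R^3\,\E P_j(Y)+RT^{3/50}\big).
\end{equation}
We have $n_j\le\log T/\log\log T$ and $J\ll\log\log T$. The second term in \eqref{afterTrace}, summed over all $j$, is therefore at most $RT^{3/50+o(1)}$. This is $O(R^3)$, because $R^2\ge T^{1/5}$.

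It remains to sum the first term. The blocks $I_i$ are disjoint, so the factors of $P_j(Y)$ are independent. By \eqref{block1} and Lemma~\ref{Lem-local},
\begin{equation}\label{meanP}
\E P_j(Y)\le e^{O(n_j)}\,\E Q_j(Y).
\end{equation}

\subsection{The sum over $\cF_J$}

Here $Q_J=1$ and $n_J<2n_*$. By \eqref{meanP}, the first term in \eqref{afterTrace} is $O(R^3)$.

\subsection{The sums over $\cF_j$ with $j<J$}

The sum defining $Q_j$ has $J-j\le n_j$ terms. By \eqref{block2} and \eqref{meanP}, the first term in \eqref{afterTrace} is at most
\[
R^3\exp\Big(Cn_j-10^{-5}\,\frac{n_j}2\log\frac{n_j}2\Big)
\]
for some constant $C$. Since $n_j=2^{J-j}n_J$, the sum of these quantities over $j<J$ is $O(R^3)$. This proves Proposition~\ref{Prop-mean}, and with it Theorem~\ref{Thm1}. \qed

\section{Proof of Theorem~\ref{Thm2}}

The hypothesis of Theorem~\ref{Thm2} is that
\[
L^S(\tfrac12,\pi\times\pi\times\sigma_\nu)\ll_\varepsilon(T+|t_\nu|)^\varepsilon .
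\]
The lower bound $L^S(1,\Ad\sigma_\nu)\gg_\varepsilon(1+|t_\nu|)^{-\varepsilon}$ is known unconditionally, and it applies to $\pi$ as well. It is due to Hoffstein and Lockhart \cite{HoLo} over $\mathbb{Q}$; for number fields see \cite{HoRa,Ba}. For dihedral forms it is the classical bound for Hecke $L$-functions, since only finitely many quadratic extensions of $F$ occur. Thus \eqref{lindelof} holds without GRH.

Insert \eqref{lindelof} and Weyl's law into \eqref{parseval}. This gives
\[
\Var(r)\ll_\varepsilon T^\varepsilon(Tr)^{-2}\qquad(1/T\le r\le r_0).
\]
The argument of \S\ref{Sec-stopping} used GRH only through the bound for $\Var(2r)$ in \eqref{count}. That inequality now becomes $Nr^3\ll T^\varepsilon\rho_k^{-2}$. Hence $\Omega_k$ is empty unless $\rho_k\ll T^{3/5+\varepsilon}$, and \eqref{onOmega} is replaced by
\[
\sup_{\Omega_k}|\phi|\ll\rho_k,\qquad\int_{\Omega_k}\phi^4\ll T^\varepsilon\rho_k^{-1}.
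\]
The first estimate gives the bound for $\|\phi\|_\infty$. Together the two estimates give $\int_{\Omega_k}|\phi|^5\ll T^\varepsilon$. There are $O(\log T)$ sets $\Omega_k$, and $\phi$ is bounded outside their union. Therefore $M_5(\phi)\ll T^{2\varepsilon}$. \qed

\end{document}
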